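\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\norm#1{\left\| #1 \right\|}
\def\fnorm#1{\left\| #1 \right\|_{F}}
\def\Ot{\widetilde{O}}
\def\one{\mathbf{1}}
\def\calL{\mathcal{L}}
\def\calE{\mathcal{E}}
\def\calU{\mathcal{U}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{Smoothed Analysis of Interior-Point Algorithms:\\
Fewer than $\sqrt{m}$ Iterations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Gaussian perturbations can reduce the number of iterations
needed to solve a linear program by a polynomial factor.
Spielman and Teng proved that a program with $m$ constraints, whose data
have norm at most $1$ and are perturbed with standard deviation $\sigma$,
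can be solved exactly in $O(\sqrt{m}\log(m/\sigma))$ expected
interior-point iterations. They conjectured that fewer suffice.
We prove this for $\sigma\geq m^{-13/12+\xi}$, for every fixed $\xi>0$,
with no further assumption on the unperturbed program.
When the perturbation is a constant fraction of the data, our algorithm
takes $\Ot(m^{1/2-1/174})$ iterations.
The conjecture remains open for smaller $\sigma$.
\end{abstract}

\section{Introduction}

In the smoothed analysis of Spielman and Teng~\cite{ST}, the perturbation
improves the logarithmic factor in the iteration count of an
interior-point method, and leaves the factor $\sqrt{m}$ as it is.
Our aim is to improve the latter.
We describe our approach informally (Section~\ref{sec:informal}),
fix the model (Section~\ref{sec:formal}) and the notation
(Section~\ref{sec:notation}), and then review earlier bounds and state our
own (Section~\ref{sec:ipa}).
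Next, we reduce linear programming to finding the sign of the value of a
matrix game (Section~\ref{sec:sign}) and give the outline of our analysis
of that problem (Section~\ref{sec:outline}).
The details concern the initialization (Section~\ref{sec:init}),
the geometry of the path we follow (Section~\ref{sec:geometric}),
and the probability estimates (Section~\ref{sec:prob}).
Section~\ref{sec:connection} relates what is left of the conjecture to
worst-case complexity.

\subsection{Intuitive Introduction to the Algorithm}\label{sec:informal}

Every inequality of a linear program has a slack and a multiplier, and at
the optimum one of the two vanishes.
The logarithmic barrier gives all $m$ inequalities the same weight, and
its iteration bound is the square root of the total weight.
Near the optimum of a perturbed program, this is wasteful: for all but a
small fraction of the inequalities, one can already see which of the two
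quantities will vanish.

There are two obstacles to using this observation.
First, we must get near the optimum in fewer than $\sqrt{m}$ iterations.
We only need moderate accuracy, and we obtain it by accelerating Newton's
method on a regularized problem.
Second, a few of our guesses will be wrong, and we do not know which.
We therefore weight each inequality by a leverage score that measures how
easily the guess for it could be overturned.
The perturbation ensures that these scores have a small sum along the
entire path.

\subsection{Formal Description of the Model}\label{sec:formal}

As in~\cite{ST}, we consider the program
\[
 \max\ cx\quad\text{such that}\quad Ax\leq b,\quad x\geq 0,
\]
where $A$ is an $m$-by-$n$ matrix and $m\geq n$.
A \emph{Gaussian perturbation of standard deviation $\sigma$} adds an
independent Gaussian of mean $0$ and variance $\sigma^{2}$ to every entry.
We compute with real numbers.

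An \emph{iteration} inverts one Newton matrix of order $O(m)$, and performs
$O(1)$ matrix-vector products and $O(m\log m)$ other scalar operations.
Our Newton matrices are skew-symmetric matrices formed from the data, plus
a diagonal matrix, with at most two further rows and columns.
As in methods based on the volumetric barrier, we make use of the diagonal
of the inverse.
An iteration can be carried out in polylogarithmic parallel time with
polynomially many processors~\cite{Csanky}.

\section{Notation and Norms}\label{sec:notation}

Products, quotients, ceilings and inequalities of vectors are taken
entrywise, and $\one$ is the all-ones vector.
We write $\norm{\cdot}$ for the Euclidean and operator norms,
$\fnorm{\cdot}$ for the Frobenius norm, and
$\norm{z}_{H}=\sqrt{z^{T}Hz}$.
The sub-matrix of $B$ with rows $V$ and columns $U$ is $B_{V,U}$, its
$i$th row is $B_{i}$, and $\bar{U}$ is the complement of $U$.
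We call the last entry of the last row of $B$ its \emph{corner}, and let
$B^{\circ}$ be $B$ with its corner replaced by zero.
The notation $\Ot$ hides powers of $\log m$, or of $\log N$ when the
dimension is called $N$.
We assume that the dimension exceeds a sufficiently large constant.

\section{Complexity of Interior Point Algorithms}\label{sec:ipa}

Renegar's algorithm~\cite{Renegar} reaches optimality gap $\epsilon$ in a
number of iterations that is $O(\sqrt{m})$ times the logarithm of
$m\,C(A,b,c)\fnorm{A,b,c}/\epsilon$, where $C(A,b,c)$ is his condition
number.
Dunagan, Spielman and Teng~\cite{DST} bounded this condition number for
perturbed programs.
Spielman and Teng~\cite{ST} analyzed a termination step, which makes tight
the $n$ inequalities of least slack.
It finds the optimum $x^{*}$ from every feasible point whose gap is below
a threshold $\delta(A,b,c)$, taken to be infinite when there is no optimum.
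We will need their results in the following form, which combines the main
theorem of~\cite{DST} with Lemmas~6.5 and~6.8 of~\cite{ST} and the usual
tail bound for the norm of a Gaussian vector.

\begin{proposition}[Dunagan-Spielman-Teng, Spielman-Teng]\label{pro:known}
There is a constant $c_{0}$ with the following property.
Let $(A,b,c)$ be a Gaussian perturbation, of standard deviation
$\sigma\leq 1/\sqrt{mn}$, of data of Frobenius norm at most $1$, and let
$0<\xi\leq 1/2$.
With probability at least $1-\xi$, each of $\fnorm{A,b,c}$, $C(A,b,c)$,
$1/\delta(A,b,c)$ and, if there is an optimum, $\norm{x^{*}}$ is at most
$(m/\sigma\xi)^{c_{0}}$.
\end{proposition}

This gives $O(\sqrt{m}\log(m/\sigma))$ expected iterations, from which
Spielman and Teng derive their main theorem, a bound of
$O(m^{3}\log(m/\sigma))$ arithmetic operations.
They conjecture that the smoothed number of iterations is
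smaller~\cite[Section 3]{ST}.

Later work has greatly reduced the cost of the iterations.
Up to logarithmic factors, a linear program can be solved in about the
time of a matrix multiplication~\cite{CLS}, or in time
$mn+n^{2.5}$~\cite{BLL}.
Strongly polynomial algorithms~\cite{OpenAI,LTF} have removed the
dependence on $\sigma$, at the price of a polynomial of high degree.
The number of iterations has been harder to improve.
Vaidya and Atkinson~\cite{VA} replaced $\sqrt{m}$ by $(mn)^{1/4}$, and
Lee and Sidford~\cite{LS} by $\Ot(\sqrt{n})$; neither helps when $n$ is
comparable to $m$.
Smaller exponents are known for special problems, such as unit-capacity
flows~\cite{Madry} and the scaling of $M$-matrices~\cite{Vladu,LST}.
For general programs, the square root appears even in the average-case
analysis of Anstreicher, Ji, Potra and Ye~\cite{AJPY}.
We prove:

\begin{theorem}[Smoothed number of iterations]\label{thm:main}
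Let $\hat{A}$ be an $m$-by-$n$ matrix, $m\geq n$, let
$\|\hat{A},\hat{b},\hat{c}\|_{F}\leq 1$, and let $(A,b,c)$ be a Gaussian
perturbation of $(\hat{A},\hat{b},\hat{c})$ of standard deviation
$\sigma$, where $m^{-13/12}\leq\sigma\leq 1/\sqrt{mn}$.
Set $\rho=\min(1,m\sigma)$.
There is a randomized interior-point algorithm that, given $(A,b,c)$ and
$\rho$, finds the exact optimum or determines that the program is
infeasible or unbounded, and whose expected number of iterations is
\[
 \Ot\left(\sqrt{m}\,\bigl(m\rho^{12}\bigr)^{-1/174}\right).
\]
\end{theorem}

When $n=m$, the parameter $\rho$ is the typical norm of the perturbation.
The bound is $\Ot(m^{1/2-1/174})$ for constant $\rho$, and it is
polynomially smaller than $\sqrt{m}$ whenever
$\sigma\geq m^{-13/12+\xi}$ for a fixed $\xi>0$.
It also bounds the expected parallel time.
As far as we know, it is the first bound for general perturbed programs
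that is polynomially below $\sqrt{\min(m,n)}$ when $n$ is comparable to $m$.
Our improvement concerns iterations and parallel time; we do not improve
on the number of arithmetic operations in~\cite{CLS,BLL}.

\section{The Sign Problem}\label{sec:sign}

The \emph{sign problem} for an $m'$-by-$n'$ matrix $B$ is to find either
an $x>0$ with $Bx<0$, or a $y>0$ with $B^{T}y>0$.
We write $N=m'+n'$.
Most of this paper is devoted to the following theorem.

\begin{theorem}[Smoothed complexity of the sign problem]\label{thm:sign}
Fix a constant $C\geq1$, and let $N^{-1/12}\leq\rho\leq 1$.
There is a deterministic algorithm that performs
$\Ot(\sqrt{N}(N\rho^{12})^{-1/174})$ iterations and has the following
property.
Suppose that $\|\hat{B}^{\circ}\|_{F}\leq 1$, that the corner of $\hat{B}$
has absolute value at most $N^{C}$, and that
$\rho/N\leq\sigma\leq 2/\sqrt{m'n'}$.
If $B$ is a Gaussian perturbation of $\hat{B}$ of standard deviation
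$\sigma$, then the algorithm solves the sign problem for $B$ with
probability at least $1-N^{-C}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{pro:known}, there is an $\Omega=m^{c_{1}}$, with
$c_{1}$ constant, such that with probability $1-1/m$ we have
$\delta(A,b,c)\geq 1/\Omega$ and, if there is an optimum,
$|cx^{*}|\leq\Omega/2$.
Assume that this happens. We apply Theorem~\ref{thm:sign}, with
$C=2c_{1}+2$, to the matrices
\[
 \begin{pmatrix}A&-b\end{pmatrix},\qquad
 \begin{pmatrix}A\\-c\end{pmatrix},\qquad
 B_{\zeta}=\begin{pmatrix}A&-b\\-c&\zeta\end{pmatrix}.
\]
Solving the first gives a feasible point or a proof of infeasibility.
Solving the second gives an improving ray or a dual feasible point.
So we may assume that there is an optimum.
After division by its last coordinate, a solution for $B_{\zeta}$ is either
a feasible point of value greater than $\zeta$ or a dual feasible point of
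value less than $\zeta$.

We search for the optimal value in $[-\Omega,\Omega]$, always choosing
$\zeta$ uniformly from the middle third of the current interval.
After $O(\log m)$ steps the interval is shorter than $1/\Omega$.
Its left endpoint has moved, so we hold a feasible point from which the
termination step finds $x^{*}$.
We verify optimality by computing the dual solution for the same basis.

The corner of $B_{\zeta}$ is not Gaussian, and depends on the data.
However, the sum of the Gaussian densities of standard deviation $\sigma$
centered at the multiples of $\sigma$ in $[-\Omega,\Omega]$ is at least
$1/5\sigma$ throughout that interval, and it has at most $3\Omega/\sigma$
terms.
Theorem~\ref{thm:sign} therefore shows that the set of
$\zeta\in[-\Omega,\Omega]$ for which the algorithm fails on $B_{\zeta}$ has
expected measure at most $15\Omega N^{-C}$.
Each $\zeta$ is drawn from an interval of length at least $1/3\Omega$, so
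the probability of any failure during the search is
$O(\Omega^{2}N^{-C}\log m)=O(1/m)$.

If a call or the final verification fails, we run the algorithm
of~\cite{ST}.
By Proposition~\ref{pro:known}, its number of iterations has second moment
$O(m\log^{2}m)$.
As it is run with probability $O(1/m)$, the Cauchy-Schwarz inequality
bounds its contribution to the expectation by $O(\log m)$.
\end{proof}

\section{Smoothed Analysis of the Sign Problem}\label{sec:outline}

We first normalize the problem.
Multiply $B$ by $\sqrt{N}$, write its perturbation as a sum of two
independent perturbations, one of standard deviation
$\sigma_{0}=\rho/\sqrt{N}$, and condition on the other.
Except with probability $e^{-N}$, what we obtain is a Gaussian perturbation
of standard deviation $\sigma_{0}$ of a matrix $\hat{B}$ with
$\|\hat{B}^{\circ}\|_{F}\leq 7\sqrt{N}$ and with corner at most
$N^{C+1}/2$ in absolute value.
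From now on, $B$ denotes such a perturbation. Our parameters are
\[
 k=\left\lceil N\min\left((N\rho^{12})^{-2/87},\ \log^{-3}N\right)
   \right\rceil,\quad
 \gamma=\frac{k}{N},\quad
 \epsilon=\rho^{3}\gamma^{21/2},\quad
 \tau=\sigma_{0}\gamma^{2}.
\]
Note that $k\geq N^{0.97}$.

For positive vectors $u$ and $v$, the \emph{$(u,v)$-game} is the following
pair of dual programs:
\begin{align*}
 \min\ t_{P}&\quad\text{such that}\quad
   s_{y}=t_{P}v-Bx\geq 0,\quad u^{T}x=1,\quad x\geq 0,\\
 \max\ t_{D}&\quad\text{such that}\quad
   s_{x}=B^{T}y-t_{D}u\geq 0,\quad v^{T}y=1,\quad y\geq 0.
\end{align*}
We collect the variables in the $N$-vectors $z=(x,y)$ and
$s=(s_{x},s_{y})$.
The \emph{gap} of a feasible pair is $t_{P}-t_{D}=z^{T}s$.
The value of the $(\one,\one)$-game is denoted $\val(B)$.
Two coordinates of $z$, the last of $x$ and the last of $y$, belong to the
corner; we call them the \emph{corner coordinates}.

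The algorithm will choose $u$ and $v$ after looking at $B$, so we restrict
them to a small family.
Let $\calU$ be the set of vectors, of dimension $n'$ or $m'$, of the form
$\lceil\sqrt{k}\,x\rceil/\sqrt{k}$ with $x>0$ and $\norm{x}\leq 2$.
Such a vector has entries at most $3$ and norm at most $3/\sqrt{\gamma}$,
and at most $4k$ of its entries differ from $1/\sqrt{k}$.
Thus, $|\calU|\leq N^{O(k)}$.

\begin{definition}[Good matrices]\label{def:good}
The matrix $B$ is \emph{good} if
\begin{itemize}
\item[(G1)] $\fnorm{B^{\circ}}\leq 10\sqrt{N}$, its corner is at most
 $N^{C+1}$ in absolute value, and $|\val(B)|\geq N^{-C-3}$;
\item[(G2)] each square sub-matrix of $B$ has fewer than $4k$ singular
 values that are at most $\rho\gamma/100$; and
\item[(G3)] for all $u,v\in\calU$, the $(u,v)$-game has an optimal pair
 $(z^{*},s^{*})$ in which $z^{*}+s^{*}>0$, the supports of $x^{*}$ and
 $y^{*}$ have the same size, and at most $2k\log^{2}N$ indices satisfy
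 $z^{*}_{i}+s^{*}_{i}\leq\tau$.
\end{itemize}
\end{definition}

Sections~\ref{sec:init}, \ref{sec:geometric} and~\ref{sec:prob},
respectively, prove the next three lemmas.
The first two are deterministic.

\begin{lemma}[Initialization]\label{lem:init}
If $B$ is good, then $\Ot((\sqrt{N}/\epsilon)^{2/3})$ iterations suffice
either to solve the sign problem, or to find $u,v\in\calU$ and a feasible
pair for the $(u,v)$-game with gap $\Gamma\leq 8\epsilon$ in which
\[
 z_{i}s_{i}\geq\Gamma/(KN)>0\quad\text{for all $i$},
 \qquad\text{where }K=100/\sqrt{\gamma}.
\]
\end{lemma}

\begin{lemma}[Path following]\label{lem:path}
If $B$ is good, then from the pair provided by Lemma~\ref{lem:init},
$\Ot(\sqrt{N}\gamma^{1/4})$ iterations suffice to find a feasible pair with
$z>0$ and gap at most $N^{-C-4}$.
\end{lemma}

\begin{lemma}[Probability of being good]\label{lem:good}
$B$ is good with probability at least $1-2N^{-C-1}$.
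\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sign}]
Suppose that $B$ is good.
The entries of $u$ and $v$ lie in $(0,3]$, so the value of the
$(u,v)$-game is at least $|\val(B)|/9>N^{-C-4}$ in absolute value.
The pair from Lemma~\ref{lem:path} thus has $t_{P}<0$ or $t_{D}>0$, and
$x$ or $y$ solves the sign problem.
Up to logarithmic factors, $(N\rho^{12})^{-1/6}$ equals $\gamma^{29/4}$.
Hence
\[
 (\sqrt{N}/\epsilon)^{2/3}
 =\sqrt{N}\,(N\rho^{12})^{-1/6}\gamma^{-7}
 =\Ot(\sqrt{N}\gamma^{1/4}),
\]
and both phases take $\Ot(\sqrt{N}(N\rho^{12})^{-1/174})$ iterations.
On every input, we stop the algorithm when it reaches this bound.
\end{proof}

\section{Initialization}\label{sec:init}

Let
\[
 M=\frac{1}{\epsilon}\begin{pmatrix}0&B^{T}\\-B&0\end{pmatrix},
\]
let $M^{\circ}$ be formed in the same way from $B^{\circ}$, and set
$\kappa=2\fnorm{M^{\circ}}=O(\sqrt{N}/\epsilon)$.
Set $\pi_{i}=1/4$ for the two corner coordinates, and
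$\pi_{i}=1/(4N)+\norm{M^{\circ}_{i}}^{2}/\kappa^{2}$ for the others.
Then $\sum_{i}\pi_{i}\leq 1$ and $\pi_{i}\geq 1/(4N)$.
We will solve systems
\begin{equation}\label{eqn:reg}
 (\Lambda+M)z-\pi/z=g,\qquad z>0,
\end{equation}
where $\Lambda$ is diagonal, with an entry $\lambda_{x}\geq 1$ on all
coordinates of $x$ and an entry $\lambda_{y}\geq 1$ on all those of $y$.
Such a system describes the saddle point of a strongly convex-concave
function with logarithmic barriers, and has a unique solution.

We will show that the system with $\Lambda=I$ can be solved in
$\Ot(\kappa^{2/3})$ iterations.
The acceleration is that of the proximal point method of
G\"uler~\cite{Guler}.
The exponent $2/3$ is familiar from the ball-oracle method of Carmon
et al.~\cite{Carmon}, and related rates were recently obtained for monotone
variational inequalities~\cite{ZWZ,ZCP}.
We also borrow the device of extending a function quadratically outside a
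box, which is used in~\cite{BCLL}.

All our systems have data bounded by a polynomial in $N$.
Their solutions satisfy $z^{T}\Lambda z=g^{T}z+\sum_{i}\pi_{i}$, so their
coordinates are polynomially bounded above, and then, by~\eqref{eqn:reg},
below.
In this section, to \emph{compute} a solution means to do so within error
$N^{-c}$, for a constant $c$ as large as we please.
Each inequality below, applied to the computed points, then holds up to an
additive $N^{-c+O(1)}$.
We only add up polynomially many of them, and so we omit these errors.

\begin{lemma}[Solving from a nearby point]\label{lem:local}
Let $z$ solve~\eqref{eqn:reg}.
Given any $\tilde{z}\in\mathbb{R}^{N}$ with
$\norm{\tilde{z}-z}_{\Lambda}\leq\sqrt{\lambda_{x}\lambda_{y}}/(20\kappa)$,
we can compute $z$ in $O(\log N)$ iterations.
\end{lemma}

\begin{proof}
Let $z'>0$ solve
$(\Lambda+M-M^{\circ})z'-\pi/z'=g-M^{\circ}\tilde{z}$.
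This system splits into scalar quadratic equations and one block of two
equations for the corner coordinates, which we solve by bisection.
The vector $z$ solves the same system with $M^{\circ}z$ in place of
$M^{\circ}\tilde{z}$.
Let $I$ be the block, of size one or two, that contains $i$, and let
$\lambda_{j}=\Lambda_{jj}$.
Subtracting the systems and using skew-symmetry gives
\[
 \sum_{j\in I}\Bigl(\lambda_{j}+\frac{\pi_{j}}{z_{j}z'_{j}}\Bigr)
   (z_{j}-z'_{j})^{2}
 =\sum_{j\in I}(z_{j}-z'_{j})\,M^{\circ}_{j}(\tilde{z}-z).
\]
A row of $M^{\circ}$ indexed by $x$ acts only on $y$, and vice versa.
Also, $\sum_{j\in I}\|M^{\circ}_{j}\|^{2}\leq\kappa^{2}\pi_{i}$.
Therefore,
\[
 \pi_{i}\frac{(z_{i}-z'_{i})^{2}}{z_{i}z'_{i}}
 \leq\sum_{j\in I}\frac{(M^{\circ}_{j}(\tilde{z}-z))^{2}}{4\lambda_{j}}
 \leq\frac{\kappa^{2}\pi_{i}\norm{\tilde{z}-z}_{\Lambda}^{2}}
          {4\lambda_{x}\lambda_{y}}
 \leq\frac{\pi_{i}}{1600},
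\]
and $z_{i}/z'_{i}\in[0.97,1.03]$.

Outside $[0.9z'_{i},1.1z'_{i}]$, replace the function $1/z_{i}$
in~\eqref{eqn:reg} by its tangent at the nearer endpoint.
Then $z$ also solves the modified system.
Let $H=\Lambda+\diag(\pi/z'^{2})$.
The Jacobian of the modified system is everywhere $M$ plus a diagonal
matrix between $3H/4$ and $5H/4$.
By skew-symmetry, $\norm{(H+M)^{-1}e}_{H}\leq\norm{e}_{H^{-1}}$ for all $e$.
So Newton steps with the fixed matrix $H+M$, started at $z'$, each divide
the $H$-norm of the error by at least $4$.
\end{proof}

\begin{lemma}[Solving from any point]\label{lem:homotopy}
Let $z$ solve~\eqref{eqn:reg}.
Given a polynomially bounded $\tilde{z}$, we can compute $z$ in
$\Ot(1+\kappa\Delta/\sqrt{\lambda_{x}\lambda_{y}})$ iterations, where
$\Delta=\norm{\tilde{z}-z}_{\Lambda}$ need not be known.
\end{lemma}

\begin{proof}
Let $\Phi(z)=(\Lambda+M)z-\pi/z-g$, so that
$(\Phi(z_{1})-\Phi(z_{2}))^{T}(z_{1}-z_{2})
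 \geq\norm{z_{1}-z_{2}}_{\Lambda}^{2}$ for positive $z_{1},z_{2}$.
For $\theta\geq 1$, let $z(\theta)$ solve
$\Phi(z)+(\theta-1)\Lambda(z-\tilde{z})=0$.
This is a system of the form~\eqref{eqn:reg}, with $\theta\Lambda$ in place
of $\Lambda$.
Comparing $z(\theta)$ with $z(1)$ gives
$(\tilde{z}-z(\theta))^{T}\Lambda(z(\theta)-z(1))\geq 0$, and so
$\norm{\tilde{z}-z(\theta)}_{\Lambda}\leq\Delta$.
The left-hand side of the system for $\theta'$, evaluated at $z(\theta)$,
is $(\theta'-\theta)\Lambda(z(\theta)-\tilde{z})$, and so
\[
 \norm{z(\theta')-z(\theta)}_{\Lambda}
 \leq\frac{|\theta-\theta'|}{\theta'}\norm{z(\theta)-\tilde{z}}_{\Lambda}.
\]
Let $r_{0}=\sqrt{\lambda_{x}\lambda_{y}}/(40\kappa)$.
Lemma~\ref{lem:local} computes $z(\theta)$ from any point within
$\Lambda$-distance $2r_{0}\sqrt{\theta}$ of it.
We may thus start from $\tilde{z}$ with a polynomially large $\theta$, and
repeatedly divide $\theta$ by
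$1+\min(1,r_{0}/\norm{z(\theta)-\tilde{z}}_{\Lambda})$, stopping at $1$.
This takes $O((1+\Delta/r_{0})\log N)$ steps.
\end{proof}

\begin{lemma}[Acceleration]\label{lem:accel}
Let $r=(r_{x},r_{y})$ with $\norm{r_{x}}=\norm{r_{y}}=1$.
In $\Ot(1+\kappa^{2/3})$ iterations, we can find a $z>0$ with
$\norm{z}\leq 2$ and $z+Mz-r\geq\pi/(2z)$.
\end{lemma}

\begin{proof}
The solution $\bar{z}=(\bar{x},\bar{y})$ of~\eqref{eqn:reg} with
$\Lambda=I$ and $g=r$ satisfies
$\norm{\bar{z}}^{2}\leq 1+\sqrt{2}\norm{\bar{z}}$, so
$\norm{\bar{z}}<1.94$, and it suffices to compute $\bar{z}$.
It is the saddle point of
\[
 \tfrac12\norm{x}^{2}-r_{x}^{T}x-\pi_{x}^{T}\log x
 +\tfrac{1}{\epsilon}y^{T}Bx
 -\tfrac12\norm{y}^{2}+r_{y}^{T}y+\pi_{y}^{T}\log y.
\]
Let $F(x)$ be the maximum of this function over $y>0$.
It is attained at a point $y(x)$ given by the quadratic formula.
Strong convexity in $x$ and strong concavity in $y$ imply
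\begin{equation}\label{eqn:bregman}
 F(x')-F(x)-\nabla F(x)^{T}(x'-x)
 \geq\tfrac12\norm{x'-x}^{2}+\tfrac12\norm{y(x')-y(x)}^{2}.
\end{equation}
Let $T=\lceil\kappa^{2/3}\rceil$.
We maintain a pair $(x,a)$, and replace it by the solution
$(x^{+},a^{+})$ of
\[
 T(x^{+}-x)=a^{+}-x^{+},\qquad
 T(a^{+}-a)=x^{+}-a^{+}-\nabla F(x^{+}).
\]
Eliminating $a^{+}$ gives
$\nabla F(x^{+})+(T^{2}+2T)x^{+}=(T^{2}+T)x+Ta$.
So $(x^{+},y(x^{+}))$ solves a system~\eqref{eqn:reg} with
$\lambda_{x}=(T+1)^{2}$ and $\lambda_{y}=1$.
We compute it by Lemma~\ref{lem:homotopy}, starting from
$((Tx+a)/(T+1),\,y(x))$.
As $x^{+}=(Tx+a^{+})/(T+1)$, the distance $\Delta$ in that lemma satisfies
\[
 \Delta^{2}=\norm{a^{+}-a}^{2}+\norm{y(x^{+})-y(x)}^{2}.
\]

Let $\calE=F(x)-F(\bar{x})+\frac12\norm{a-\bar{x}}^{2}$, and let
$\calE^{+}$ be its next value.
Two applications of~\eqref{eqn:bregman} give
\begin{align*}
 \calE^{+}-\calE+\tfrac12\Delta^{2}
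 &\leq\nabla F(x^{+})^{T}(x^{+}-x)+(a^{+}-a)^{T}(a^{+}-\bar{x})\\
 &=\tfrac1T\left(\nabla F(x^{+})^{T}(\bar{x}-x^{+})
    +(x^{+}-a^{+})^{T}(a^{+}-\bar{x})\right)
 \leq-\calE^{+}/T,
\end{align*}
where the last step also uses
$2(x^{+}-a^{+})^{T}(a^{+}-\bar{x})
 \leq\norm{x^{+}-\bar{x}}^{2}-\norm{a^{+}-\bar{x}}^{2}$.

Start with $a=0$ and with $x$ a polynomially small multiple of $\one$.
Then $F(x)=O(\log N)$.
Taking $y$ to be a polynomially small multiple of $\one$ shows that
$F(\bar{x})\geq-O(\log N)$.
So, initially, $\calE=O(\log N)$.
After $O(T\log N)$ steps, $\calE$ is polynomially small, and
by~\eqref{eqn:bregman} we have computed $\bar{z}$.
Over these steps $\sum\Delta^{2}=O(\log N)$, and hence
$\sum\Delta=O(\sqrt{T}\log N)$.
The total number of iterations is $\Ot(T+\kappa/\sqrt{T})=\Ot(T)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:init}]
We maintain non-negative vectors $X$ and $Y$, positive unit vectors
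$r_{x}$ and $r_{y}$, and positive scalars $\xi$ and $\xi'$, such that
\[
 BX\leq\epsilon\bigl(\xi r_{y}-\one/\sqrt{m'}\bigr),\qquad
 B^{T}Y\geq\epsilon\bigl(\one/\sqrt{n'}-\xi' r_{x}\bigr).
\]
At first, $X=0$, $Y=0$, $\xi=\xi'=1$, $r_{x}=\one/\sqrt{n'}$ and
$r_{y}=\one/\sqrt{m'}$.
In each round, Lemma~\ref{lem:accel} provides a $z=(x,y)$ with
\begin{equation}\label{eqn:round}
 \epsilon(y-r_{y})-Bx\geq\epsilon\pi_{y}/(2y),\qquad
 B^{T}y+\epsilon(x-r_{x})\geq\epsilon\pi_{x}/(2x).
\end{equation}
If $\norm{y}\leq 1/2$, we replace $(X,\xi,r_{y})$ by
$(X+\xi x,\ \xi\norm{y},\ y/\norm{y})$, which preserves the invariant.
Otherwise, if $\norm{x}\leq 1/2$, we update $(Y,\xi',r_{x})$ symmetrically.
Once $\xi$ or $\xi'$ is below $1/\sqrt{N}$, the vector $X$ or $Y$ solves
the sign problem.
So within $O(\log N)$ rounds we either solve it, or find
$\norm{x},\norm{y}\in[1/2,2]$.

In the latter case, set $u=\lceil\sqrt{k}\,x\rceil/\sqrt{k}\geq x$ and
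$v=\lceil\sqrt{k}\,y\rceil/\sqrt{k}\geq y$.
Both $u^{T}x$ and $v^{T}y$ lie in $[1/4,6/\sqrt{\gamma}]$.
By~\eqref{eqn:round}, the vectors $x/u^{T}x$ and $y/v^{T}y$ are feasible,
with $t_{P}=\epsilon/u^{T}x$ and $t_{D}=-\epsilon/v^{T}y$.
Their gap is $\Gamma=\epsilon/u^{T}x+\epsilon/v^{T}y\leq 8\epsilon$, and
the $i$th product of a variable with its slack is at least
\[
 \frac{\epsilon\pi_{i}}{2(u^{T}x)(v^{T}y)}
 =\frac{\Gamma\pi_{i}}{2(u^{T}x+v^{T}y)}
 \geq\frac{\Gamma\sqrt{\gamma}}{96N}.\qedhere
\]
\end{proof}

\section{Geometric Analysis of the Path}\label{sec:geometric}

Fix the game and the starting pair given by Lemma~\ref{lem:init}.
For each $i$, give the name $\alpha_{i}$ to whichever of the variables
$z_{i}$ and $s_{i}$ is larger at the starting pair, and the name
$\beta_{i}$ to the other.
These names never change; they record our guess that $\beta_{i}$ vanishes
at the optimum.
Let $p=\alpha\beta$ be the vector of products at the starting pair, so that
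$\sum_{i}p_{i}=\Gamma$ and $p_{i}\geq\Gamma/(KN)$.

The pairs $(\alpha,\beta)$ that satisfy the equations of the game form an
affine space $\mathcal{A}$.
Its direction space $\calL$ has dimension $N$, and every
$(\Delta\alpha,\Delta\beta)\in\calL$ satisfies
\begin{equation}\label{eqn:orth}
 \Delta\alpha^{T}\Delta\beta
 =\Delta t_{P}\,v^{T}\Delta y-\Delta t_{D}\,u^{T}\Delta x=0.
\end{equation}

We will follow a weighted path in $\mathcal{A}$.
Weighting by leverage scores is the idea of Vaidya's volumetric
barrier~\cite{Vaidya,VA}, developed further by Lee and Sidford~\cite{LS},
and the use of a guessed partition of the variables recalls the method of
Vavasis and Ye~\cite{VY}.
In~\cite{Vaidya,VA,LS}, the scores sum to the rank of the constraint
matrix.
We measure them relative to the guess, on the primal and dual sides at
once, and this allows their sum to be much smaller.

For a vector $d>0$, let $D=\diag(d)$, and give $\calL$ the norm
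\[
 \norm{(\Delta\alpha,\Delta\beta)}_{d}^{2}
 =\sum_{i}\left(d_{i}\Delta\alpha_{i}^{2}+\Delta\beta_{i}^{2}/d_{i}\right).
\]
By~\eqref{eqn:orth}, the map
$(\Delta\alpha,\Delta\beta)\mapsto D^{1/2}\Delta\alpha+D^{-1/2}\Delta\beta$
is an isometry from $\calL$ onto $\mathbb{R}^{N}$.
Let $P$ be the matrix that sends this vector to $D^{1/2}\Delta\alpha$, and
define the \emph{scores} $\ell_{i}(d)=P_{ii}$.
One iteration computes all of them.

\begin{lemma}[Properties of the scores]\label{lem:scores}
\leavevmode
\begin{itemize}
\item[(a)] $\ell_{i}(d)\in[0,1]$ is the maximum of
 $d_{i}\Delta\alpha_{i}^{2}$ over the unit vectors of $\calL$.
\item[(b)] The matrix $J=(\partial\ell_{i}/\partial\log d_{j})$ is
 symmetric, $0\preceq J\preceq 2\diag(\ell)$, and
 $\sum_{j}|J_{ij}|\leq 2\ell_{i}$.
\item[(c)] If
 $\sum_{i}d_{i}\Delta\alpha_{i}^{2}
  \leq\xi\norm{(\Delta\alpha,\Delta\beta)}_{d}^{2}$
 on a subspace of $\calL$ of codimension $j$, then
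 $\sum_{i}\ell_{i}(d)\leq j+\xi N$.
\end{itemize}
\end{lemma}

\begin{proof}
By~\eqref{eqn:orth}, $Pe$ is orthogonal to $e-Pe$ for every $e$.
So $2P-I$ is an orthogonal matrix, $\norm{P}\leq 1$, and
$P+P^{T}=2P^{T}P=2PP^{T}$.
Thus, the $i$th row and the $i$th column of $P$ both have squared norm
$\ell_{i}$.
This proves (a) and, as $\sum_{i}\ell_{i}=\fnorm{P}^{2}$, also (c).

For (b), write $\calL=\{(Xe,Ye):e\in\mathbb{R}^{N}\}$ for square matrices
$X$ and $Y$.
Then $P=D^{1/2}X(DX+Y)^{-1}D^{1/2}$, and differentiation gives
$J=\diag(\ell)-Q$, where $Q_{ij}=P_{ij}P_{ji}$.
The matrix $Q$ is symmetric and $\sum_{j}|Q_{ij}|\leq\ell_{i}$, so
$-\diag(\ell)\preceq Q\preceq\diag(\ell)$.
\end{proof}

Let $\bar{\mu}=\Gamma/k$.
For $\alpha>0$, $0<\theta\leq 1$ and $0<\mu\leq\bar{\mu}$, define
\[
 \hat{d}=\frac{p+\bar{\mu}\one}{\alpha^{2}},\qquad
 \ell=\ell(\hat{d}),\qquad
 w=\theta\bigl(p+\mu(\ell+\gamma\one)\bigr),\qquad
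 \nu=k+\sum_{i}\ell_{i}.
\]
Our path is described by $\alpha\beta=w$.
The \emph{error} of a point of $\mathcal{A}$ with $\alpha>0$ is
$\norm{(\alpha\beta-w)/\sqrt{w}}$, and the point is \emph{centered} if its
error is at most $10^{-4}\sqrt{\theta\mu\gamma}$.
As $w_{i}\geq\theta\mu\gamma$, a centered point satisfies
$w/2\leq\alpha\beta\leq 2w$.
In particular, it is strictly feasible.

\begin{lemma}[Centering]\label{lem:center}
From a point of error at most $10^{-3}\sqrt{\theta\mu}\,\gamma^{1/4}$,
we can reach a centered point in $O(\log N)$ iterations.
\end{lemma}

\begin{proof}
Let $d=w/\alpha^{2}$.
The quantities $d$, $\hat{d}$, $\ell$, $w$ and $\alpha$ in this paragraph
are those of the given point.
We have $\theta\gamma\mu/\bar{\mu}\leq d_{i}/\hat{d}_{i}\leq 2$ and
$\gamma\leq 1/2$, so
$\norm{\cdot}_{d}^{2}
 \geq(\theta\gamma\mu/\bar{\mu})\norm{\cdot}_{\hat{d}}^{2}$.
Consider a vector of $\calL$ whose $d$-norm is $1$.
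Lemma~\ref{lem:scores}(a), applied to $\hat{d}$, gives
$(\Delta\alpha_{i}/\alpha_{i})^{2}\leq\ell_{i}/(\theta\mu\gamma)$.
On the other hand,
$(\Delta\alpha_{i}/\alpha_{i})^{2}\leq 1/w_{i}\leq 1/(\theta\mu\ell_{i})$.
Taking the geometric mean, we find that on $\calL$
\begin{equation}\label{eqn:infty}
 \frac{|\Delta\alpha_{i}|}{\alpha_{i}}
 \leq\frac{\norm{(\Delta\alpha,\Delta\beta)}_{d}}
          {\sqrt{\theta\mu}\,\gamma^{1/4}}.
\end{equation}

Let $f(\alpha)=w(\alpha)/\alpha$. The Jacobian of $-f$ is
\[
 \diag(\alpha)^{-1}\bigl(\diag(w)+2\theta\mu J\bigr)\diag(\alpha)^{-1},
\]
which by Lemma~\ref{lem:scores}(b) lies between $\diag(w/\alpha^{2})$ and
$5\diag(w/\alpha^{2})$.
Consider the box in which each $\alpha_{i}$ is within a factor
$1\pm 1/200$ of its given value.
By the same lemma, each $w_{i}/\alpha_{i}^{2}$ stays within a factor $1.04$
of $d_{i}$ in this box.
So the Jacobian stays between $0.9D$ and $5.2D$.

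Let $e=\beta-f(\alpha)$; at the given point, the error is
$\norm{e}_{D^{-1}}$.
We repeatedly add the vector of $\calL$ for which
$\Delta\beta+3D\Delta\alpha=-e$.
By~\eqref{eqn:orth}, both $\norm{(\Delta\alpha,\Delta\beta)}_{d}$ and
$\norm{3D\Delta\alpha}_{D^{-1}}$ are at most $\norm{e}_{D^{-1}}$.
The new value of $e$ is $(H-3D)\Delta\alpha$, where $H$ is the average of
the Jacobian over the step.
So, while we remain in the box, each step multiplies $\norm{e}_{D^{-1}}$ by
at most $3/4$.
By~\eqref{eqn:infty}, the relative changes in each $\alpha_{i}$ sum to at
most $4\cdot 10^{-3}$, and by induction we never leave the box.
In the box, the error is at most $1.04\norm{e}_{D^{-1}}$.
\end{proof}

It remains to bound $\nu$.
Let $(z^{*},s^{*})$, or $(\alpha^{*},\beta^{*})$, be the optimal pair
of~(G3).
Of $z_{i}$ and $s_{i}$, call \emph{basic} the one that is positive at this
pair, and call the other \emph{non-basic}.

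\begin{lemma}[Sensitivity of the optimal basis]\label{lem:tableau}
There is a subspace of $\calL$ of codimension $O(k)$ on which the norm of
the basic coordinates is at most $L=O(1/\rho\gamma^{2})$ times the norm of
the non-basic coordinates.
\end{lemma}

\begin{proof}
Let $U$ and $V$ be the supports of $x^{*}$ and $y^{*}$.
By (G1), and as $B-B^{\circ}$ has rank at most one, at most $k+1$ singular
values of $B$ exceed $10/\sqrt{\gamma}$.
Require that $\Delta t_{P}=0$, so that $\Delta s_{y}=-B\Delta x$.
Require that $\Delta x$, and $\Delta x_{\bar{U}}$ padded with zeros, be
orthogonal to the corresponding right singular vectors.
Finally, require that $\Delta x_{U}$ be orthogonal to the right singular
vectors of $B_{V,U}$ whose singular values are at most $\rho\gamma/100$.
By (G2), these are $O(k)$ linear conditions. They imply
\[
 \frac{\rho\gamma}{100}\norm{\Delta x_{U}}
 \leq\norm{(\Delta s_{y})_{V}}
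   +\frac{10}{\sqrt{\gamma}}\norm{\Delta x_{\bar{U}}},\qquad
 \norm{\Delta s_{y}}\leq\frac{10}{\sqrt{\gamma}}\norm{\Delta x}.
\]
As $(s_{y})_{V}$ and $x_{\bar{U}}$ are non-basic, this proves the claim for
the primal variables. The dual variables are treated symmetrically.
\end{proof}

\begin{lemma}[The scores have small sum]\label{lem:nu}
At every centered point, $\nu=O(k\log^{2}N)$.
\end{lemma}

\begin{proof}
By~\eqref{eqn:orth}, every feasible pair satisfies
\begin{equation}\label{eqn:cross}
 \alpha^{T}\beta^{*}+\beta^{T}\alpha^{*}=\alpha^{T}\beta.
\end{equation}
We set aside four kinds of indices.
\begin{itemize}
\item[1.] Those with $\alpha^{*}_{i}+\beta^{*}_{i}\leq\tau$.
 By (G3), there are at most $2k\log^{2}N$.
\item[2.] Those with $\beta^{*}_{i}>\tau$.
 At the starting pair,
 $\alpha_{i}\geq\sqrt{p_{i}}\geq\sqrt{\Gamma/(KN)}$.
 Applying~\eqref{eqn:cross} to that pair bounds their number by
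 $\sqrt{\Gamma KN}/\tau=O(N\gamma^{3})=O(k)$.
\item[3.] Those with $p_{i}>\bar{\mu}$. There are at most $k$.
\item[4.] Those with $\alpha_{i}<\gamma\alpha^{*}_{i}/(32K)$.
 Each of them has $\beta_{i}\alpha^{*}_{i}\geq 16Kw_{i}/\gamma$.
 By~\eqref{eqn:cross}, their number is at most
 \[
  \frac{\gamma}{8K}\cdot\frac{\sum_{i}w_{i}}{\min_{i}w_{i}}
  \leq\frac{\gamma}{8K}\cdot\frac{\Gamma+\mu\nu}{\Gamma/(KN)+\mu\gamma}
  \leq\frac{\gamma}{8K}\Bigl(KN+\frac{\nu}{\gamma}\Bigr)
  \leq\frac{\nu}{4}.
 \]
\end{itemize}
For every other index, $\alpha_{i}$ is basic, and $\hat{d}_{i}$ is at most
\[
 d_{0}=2\bar{\mu}\Bigl(\frac{32K}{\gamma\tau}\Bigr)^{2}
 =O(\epsilon\rho^{-2}\gamma^{-8})=O(\rho\gamma^{5/2}).
\]
In the subspace of Lemma~\ref{lem:tableau}, impose
$\Delta\alpha_{i}=\Delta\beta_{i}=0$ for every index that we set aside.
The resulting subspace of $\calL$ has codimension at most
$\nu/2+O(k\log^{2}N)$.
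On it, $\norm{\Delta\alpha}\leq L\norm{\Delta\beta}$, and so
\[
 \sum_{i}\hat{d}_{i}\Delta\alpha_{i}^{2}
 \leq(d_{0}L)^{2}\sum_{i}\Delta\beta_{i}^{2}/\hat{d}_{i},
 \qquad\text{where }(d_{0}L)^{2}=O(\gamma).
\]
Lemma~\ref{lem:scores}(c) now gives $\nu\leq\nu/2+O(k\log^{2}N)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:path}]
Begin with $\theta=1$ and $\mu=\gamma\min_{i}p_{i}/(4\cdot 10^{8}N)$.
The squared error of the starting pair is at most
$4N\mu^{2}/\min_{i}p_{i}$, so this pair is centered.
We first raise $\mu$ to $\bar{\mu}$, by factors of at most $1+h$, and then
lower $\theta$ by factors of $1-h$.
Here $h=10^{-4}\gamma^{1/4}/\sqrt{\nu}$, with $\nu$ evaluated at the current
point.

Let $\Delta w$ be the resulting change in $w$.
When we raise $\mu$, we have
$\sum_{i}\Delta w_{i}^{2}/w_{i}\leq h^{2}\mu\nu$.
When we lower $\theta$, this sum is
$h^{2}\theta(\Gamma+\bar{\mu}\nu)\leq 2h^{2}\theta\bar{\mu}\nu$.
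In either case, the point satisfies the hypothesis of
Lemma~\ref{lem:center} for the new parameters, and we center it again.

The ratio of $\bar{\mu}$ to the initial $\mu$ is polynomial in $N$.
The gap of a centered point is at most $2\sum_{i}w_{i}=O(\theta N)$, so we
may stop at a polynomially small $\theta$.
By Lemma~\ref{lem:nu}, the number of steps is
$\Ot(\sqrt{k}/\gamma^{1/4})=\Ot(\sqrt{N}\gamma^{1/4})$.
\end{proof}

\section{Bounds on the Probabilities}\label{sec:prob}

Conditions (G2) and (G3) concern exponentially many sub-matrices and games,
so we need exponentially small bounds for each.
For (G2), we follow Nguyen's argument~\cite{Nguyen} for counting small
singular values.
For (G3), we follow the principle used in~\cite{ST}: a bad configuration is
unlikely if it can be moved to many others of comparable density.
We move many small coordinates at once, so that the gains multiply.

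We use the restricted invertibility theorem of Spielman and
Srivastava~\cite{SS} in the following form.
If $Z$ is a $j$-by-$4k$ matrix with orthonormal columns, then it has a set
$S$ of $k$ rows for which the least eigenvalue of $Z_{S}Z_{S}^{T}$ is at
least $k/j$.

\begin{lemma}[Few small singular values]\label{lem:singular}
Condition (G2) fails with probability at most $e^{-N}$.
\end{lemma}

\begin{proof}
Suppose that a $j$-by-$j$ sub-matrix $X$ violates (G2).
Then $\norm{XZ}\leq\rho\gamma/100$ for some $j$-by-$4k$ matrix $Z$ with
orthonormal columns.
Choose $S$ as above, and let $Y$ be the pseudo-inverse of $Z_{S}$, so that
$Z_{S}Y=I$ and $\fnorm{Y}^{2}\leq j\leq N$.
Let $\Pi$ be the projection onto a $k$-dimensional subspace orthogonal to
the columns of $X$ outside $S$, chosen as a function of those columns.
Then $\Pi X_{:,S}=\Pi XZY$, and so
\[
 \fnorm{\Pi X_{:,S}}\leq\rho\gamma\sqrt{N}/100=\sigma_{0}k/100.
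\]
For a fixed choice of the sub-matrix and of $S$, and conditioned on the
other columns, $\Pi X_{:,S}$ is a $k^{2}$-dimensional Gaussian of standard
deviation $\sigma_{0}$.
Multiplying its maximum density by the volume of the ball bounds the
probability of the displayed event by $(\sqrt{e}/100)^{k^{2}}$.
There are at most $3^{N}$ choices, and $k^{2}\geq N$.
\end{proof}

\begin{lemma}[Few small coordinates]\label{lem:small}
Let $k_{1}=\lceil k\log^{2}N\rceil$.
For fixed $u,v\in\calU$, the $(u,v)$-game violates (G3) with probability at
most $e^{-N}+O(N^{2})e^{-k_{1}}$.
\end{lemma}

\begin{proof}
We first isolate a part of the perturbation that acts only on the
right-hand sides.
Let $\sigma_{1}=\sigma_{0}\sqrt{\gamma}/6$, and let $g$ and $h$ be
independent standard Gaussian vectors.
The inner product of $\sigma_{1}(gu^{T}+vh^{T})$ with a matrix $Z$ has
variance
$\sigma_{1}^{2}(\norm{Zu}^{2}+\|Z^{T}v\|^{2})
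 \leq\sigma_{0}^{2}\fnorm{Z}^{2}$.
So we may write
\[
 B=B'+\sigma_{1}(gu^{T}+vh^{T}),
\]
where $B'$ is independent of $g$ and $h$, and is Gaussian with mean
$\hat{B}$ and covariance at most $\sigma_{0}^{2}I$.
Except with probability $e^{-N}$, we have
$\fnorm{B'^{\circ}}\leq 10\sqrt{N}$. We fix such a $B'$.

For $\eta\in\mathbb{R}^{N}$, let $z=(x,y)$ and $s=(s_{x},s_{y})$ be the
positive and negative parts of $\eta$.
Define a map from $\mathbb{R}^{N+2}$ to itself by
\[
 \Psi(\eta,t_{1},t_{2})
 =\bigl(t_{1}v-B'x-s_{y},\ \ s_{x}-B'^{T}y+t_{2}u,\ \ u^{T}x,\ \ v^{T}y\bigr).
\]
An optimal pair, with $\eta=z^{*}-s^{*}$,
$t_{1}=t_{P}-\sigma_{1}h^{T}x^{*}$ and
$t_{2}=t_{D}-\sigma_{1}g^{T}y^{*}$, is mapped to
$(\sigma_{1}g,\sigma_{1}h,1,1)$.

The map $\Psi$ is linear on each open set obtained by fixing the signs of
all the $\eta_{i}$.
Call such a set a \emph{cell} if this linear map is invertible.
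The points outside the cells have an image of measure zero.
On a cell, $\Psi$ is block diagonal, with a primal and a dual block.
Both blocks must be square, so $x$ and $y$ have supports of the same size.
Moreover, $\Psi$ is injective on the union of the cells.
Indeed, if two of its points have the same image, then the computation
in~\eqref{eqn:orth} gives $(z-z')^{T}(s-s')=0$, that is,
$z^{T}s'+z'^{T}s=0$.
So they have the same signs, lie in the same cell, and are equal.

Next, we make the last two coordinates random.
Multiply $(x,s_{y},t_{1})$ by $\lambda_{1}$ and $(y,s_{x},t_{2})$ by
$\lambda_{2}$, where $\lambda_{1}$ and $\lambda_{2}$ are independent and
uniform in $[1,1+1/N]$.
This preserves the cells, and the image becomes
$(\lambda_{1}\sigma_{1}g,\lambda_{2}\sigma_{1}h,\lambda_{1},\lambda_{2})$.
The density of this vector is at most $O(N^{2})\varphi$, where $\varphi$ is
the centered Gaussian density whose covariance $\Sigma$ is diagonal, with
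entries $(1+1/N)^{2}\sigma_{1}^{2}$ in the first $N$ places and $1$ in the
last two.
In particular, the optimal pair lies in a cell with probability $1$.
For a set $I$ of $k_{1}$ non-corner coordinates, let $S_{I}$ be the set of
points of the cells at which $|\eta_{i}|\leq 2\tau$ for all $i\in I$.
As $k_{1}+2\leq 2k\log^{2}N$, the probability that the game violates (G3)
is at most
\begin{equation}\label{eqn:union}
 O(N^{2})\sum_{I}\int_{\Psi(S_{I})}\varphi.
\end{equation}

To bound these integrals, we compare $\varphi$ with a wider Gaussian.
Let $W$ be the matrix whose columns are the derivatives of $\Psi$ with
respect to $|\eta_{i}|$, for each non-corner coordinate $i$ and each sign
of $\eta_{i}$. Then
\[
 \|\Sigma^{-1/2}W\|_{F}^{2}
 \leq\bigl(2\fnorm{B'^{\circ}}^{2}+N\bigr)/\sigma_{1}^{2}+18/\gamma
 =O(N/\sigma_{1}^{2}).
\]
Set $R=\sigma_{1}\sqrt{k_{1}/N}$, and let $\psi$ be the centered Gaussian
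density with covariance $\Sigma'=\Sigma+R^{2}WW^{T}$.
We have
$\det\Sigma'/\det\Sigma\leq\exp(R^{2}\|\Sigma^{-1/2}W\|_{F}^{2})
 =e^{O(k_{1})}$.
Also, $\norm{q}_{\Sigma'^{-1}}^{2}$ is the minimum of
$\norm{\xi}_{\Sigma^{-1}}^{2}+\norm{\Delta}^{2}/R^{2}$ over all ways of
writing $q=\xi+W\Delta$. Hence
\begin{equation}\label{eqn:compare}
 \psi(\xi+W\Delta)\geq e^{-O(k_{1})}\varphi(\xi)
 \qquad\text{for all $\xi$ and all $\norm{\Delta}\leq R\sqrt{k_{1}}$}.
\end{equation}

Let $H=\lfloor R/2\tau\rfloor\geq(\log N)/(13\gamma)$.
For each $j\in\{0,\dots,H-1\}^{I}$, move the points of $S_{I}$ by adding
$2\tau j_{i}$ to $|\eta_{i}|$ for every $i\in I$.
Each point stays in its cell, and the $H^{k_{1}}$ resulting sets are
disjoint.
By injectivity, so are their images.
Within a cell, the image is translated by a vector $W\Delta$ with
$\norm{\Delta}\leq R\sqrt{k_{1}}$.
As $\psi$ integrates to $1$, inequality~\eqref{eqn:compare} implies
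\[
 \int_{\Psi(S_{I})}\varphi\leq e^{O(k_{1})}H^{-k_{1}}.
\]
There are at most $(eN/k_{1})^{k_{1}}\leq(e/\gamma\log^{2}N)^{k_{1}}$ sets
$I$.
So the sum in~\eqref{eqn:union} is at most
$(O(1)/\log^{3}N)^{k_{1}}\leq e^{-k_{1}}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
The bounds on the norm and on the corner in (G1) fail with probability
$O(e^{-N})$, by Gaussian concentration.
Adding the same number to every entry of $B$ adds that number to $\val(B)$.
The component of the perturbation along the all-ones matrix adds a Gaussian
of standard deviation $\sigma_{0}/\sqrt{m'n'}\geq N^{-2}$ to every entry,
independently of the other components.
So $|\val(B)|<N^{-C-3}$ with probability at most $N^{-C-1}$.
Lemma~\ref{lem:singular} takes care of (G2).
Finally, there are $N^{O(k)}$ pairs $(u,v)$, and $k=O(N/\log^{3}N)$.
By Lemma~\ref{lem:small} and a union bound, (G3) fails with probability at
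most $e^{-k}$.
\end{proof}

\section{Connection to Worst-Case Complexity}\label{sec:connection}

One would like a bound of $m^{1/2-c}$ times a power of $\log(m/\sigma)$,
for some constant $c>0$ and for every $\sigma$.
We have not proved this, and Theorem~\ref{thm:main} gives no improvement
when $\sigma\leq m^{-13/12}$.
Such a bound would be a worst-case result.
An algorithm can perturb its own input, and a sufficiently small
inverse-polynomial perturbation barely changes the optimal value of a
program whose condition number is polynomial~\cite{RenegarPert}.
The optimal value of every such program could then be approximated to
inverse-polynomial accuracy in $\Ot(m^{1/2-c})$ iterations, which to our
knowledge is an open problem when $n$ is comparable to $m$.

Our analysis loses a power of $1/\sigma$ in one place.
The initialization must reach an accuracy finer than the perturbation, and
its cost is polynomial in that accuracy.
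The second phase then takes a number of iterations that is logarithmic in
the final accuracy.
We do not expect either of the exponents $1/174$ and $13/12$ to be the best
possible.

\end{document}
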